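\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,bm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\QNC}{\mathsf{QNC}^0}
\newcommand{\QAC}{\mathsf{QAC}^0}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ket}[1]{|#1\rangle}

\title{Parity Stays Hard After Shallow Quantum Preprocessing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Feed an $n$-bit string to a constant-depth quantum circuit, measure all qubits, and hand the outcome to an $\AC$ circuit. Can the latter now compute the parity of the string? Slote (ITCS 2024) conjectured that it cannot even achieve constant correlation. We prove the conjecture with an optimal bound: for classical circuits of depth $d$ and size $s$ the correlation is $2^{-\Omega(n/\log^{d-1}s)}$, the same as with no preprocessing. The quantum circuit may use any number of ancillas and arbitrary quantum advice. The proof rests on a switching lemma along a random chain in the hypercube. It also shows that $\AC$ has spectral sensitivity $n^{1-\Omega(1)}$, and that $n$-out-of-$n$ secret sharing with constant-size shares cannot be reconstructed in $\AC$.
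\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\newpage

\section{Introduction}

That parity is hard for constant-depth circuits is a founding result of circuit complexity~\cite{Ajt83,FSS84,Has86}. Its final quantitative form is due to H{\aa}stad~\cite{Has14} and Impagliazzo, Matthews, and Paturi~\cite{IMP12}: an $\AC$ circuit of depth $d$ and size $s$ has correlation at most $2^{-\Omega(n/\log^{d-1}s)}$ with the parity of $n$ bits.

Parity is also behind many unconditional quantum advantages. Constant-depth quantum circuits with bounded fan-in gates, known as $\QNC$, solve search problems that are out of reach for $\AC$~\cite{BGK18,BKST19} and, as shown very recently, for $\AC[p]$~\cite{dOH26,CC26}. In these problems the quantum circuit spreads a parity-like property of its input over many measurement outcomes. One would like to know whether a simple classical circuit can collect it again.

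\paragraph{Quantum preprocessing.}
Slote~\cite{Slo24} studied this question in the hybrid model $\AC\circ\QNC$. A \emph{depth-$D$ preprocessor} $\bm C$ receives $x\in\bits^n$ as a basis state, together with any number of ancillas in an arbitrary state that does not depend on $x$ (\emph{quantum advice}). It applies $D$ layers of disjoint one- and two-qubit gates and measures every qubit. A classical circuit $f$ then reads both $x$ and the outcome $\bm C(x)$, and outputs a bit.

Throughout, classical circuits consist of unbounded fan-in AND and OR gates over literals and constants. Their size $s\ge2$ bounds the number of gates, their depth $d\geq1$ is a constant, and logarithms are binary.

\begin{question}\label{q}
How well can $f(x,\bm C(x))$ predict $x_1\oplus\dots\oplus x_n$ on a uniform input?
\end{question}

Slote conjectured that for $f\in\AC$ and constant $D$ the correlation tends to zero. He proved this in two cases: when there are no ancillas, and when $f$ has linear size. There is a good reason to be cautious about the general case, because the same statement for $\AC[3]$ is \emph{false}. Although parity is hard for $\AC[3]$, Caha and Coiteux-Roy~\cite{CC26} compute it with probability $99\%$ in $\AC[3]\circ\QNC$. We show that nothing of the kind happens for $\AC$.

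\begin{theorem}[Main result]\label{thm:main}
For all $d$ and $D$ there is a $c>0$ such that the following holds. If $\bm C$ is a depth-$D$ preprocessor and $f$ has depth $d$ and size $s$, then for $\bm x\sim\bits^n$,
\[
\Pr\big[f(\bm x,\bm C(\bm x))=\bm x_1\oplus\dots\oplus\bm x_n\big]\le\tfrac12+2^{-cn/\log^{d-1}s}.
\]
\end{theorem}

For $d\ge2$ and $s\geq n^2$ the exponent is optimal up to the constant $c$, since classical circuits attain it unaided~\cite{Has14}.

\paragraph{Spectral sensitivity.}
Our method applies to more than parity. The \emph{sensitivity graph} of $g\colon\bits^n\to\bits$ joins two inputs if they differ in one bit and have different values. The norm $\lambda(g)$ of its adjacency matrix is the \emph{spectral sensitivity} of $g$~\cite{Hua19,ABK21}. Its square is Koutsoupias's strengthening~\cite{Kou93} of Khrapchenko's formula size bound~\cite{Khr71}.

\begin{theorem}\label{thm:lambda}
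Let $\bm C$ and $f$ be as in Theorem~\ref{thm:main}, and suppose that $\Pr[f(x,\bm C(x))=g(x)]\ge2/3$ for every $x\in\bits^n$. Then
\[
\lambda(g)\le O_{d,D}(n)\cdot\big(\log^{d-1}s\,/\,n\big)^{1/(2d+2)}.
\]
\end{theorem}

Hence every function with $\lambda(g)=\Omega(n)$, majority for instance, needs size $2^{\Omega(n^{1/(d-1)})}$ in the hybrid model. We are not aware of an earlier $o(n)$ bound on the spectral sensitivity of $\AC$ even without preprocessing. The classical sensitivity bounds~\cite{LMN93,Bop97} concern uniform inputs, whereas $\lambda(g)$ can be witnessed on an exponentially small part of the cube.

\subsection{Short messages vs.\ long messages}\label{sec:long}

A preprocessor can be viewed as $\Omega(n)$ entangled players, each of whom sees one input bit and sends $O(1)$ bits to an $\AC$ referee. Our proof uses only that the players cannot signal to each other and that their messages are short.

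The second property cannot be dropped. The following protocol, in the spirit of the Hamming weight tests of~\cite{GMW26}, computes parity with long messages. Let $e_i$ be the $i$th unit vector, and let the players share a state proportional to $\sum_i\ket{e_i}-(n-2t)n^{-1/2}\ket{0^n}$. Player $i$ applies $Z^{x_i}$ and measures in a basis whose outcome $0$ corresponds to $\ket0+n^{-1/2}\ket1$. The all-zero outcome then has probability $0$ if $|x|=t$, and probability $\Omega(1/n^2)$ otherwise. Run $n^3$ copies of this test for each odd $t\le n$, and accept if for some $t$ no copy returns all zeros. This referee has depth $3$ and errs with probability $2^{-\Omega(n)}$.

\subsection{Other related work}

The view of a preprocessor as a nonlocal game is due to Slote~\cite{Slo24}. He used it to show that the conjecture holds for every restriction-closed class of approximate degree $o(n)$, which covers linear-size $\AC$~\cite{BKT21}. No such degree bound is known for polynomial size, where the approximate degree can be $n^{1-\delta}$ for any $\delta>0$~\cite{BT20}. Our proof does not go through an upper bound on approximate degree.

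Parity was recently shown to lie outside $\QAC$, the class of constant-depth quantum circuits with unbounded Toffoli gates~\cite{Ope26}. This does not answer Question~\ref{q}. Our circuit $f$ may read each measurement outcome many times, and $\QAC$ has no fan-out with which to simulate that. Indeed, given polynomially many copies of its input, $\QAC$ does compute parity~\cite{GMW26}.

On the technical side, we build on Razborov's encoding proof of the switching lemma~\cite{Raz95,Bea94}, and on the idea of switching many formulas at once with a common decision tree~\cite{IMP12,Has14}.

\subsection{Secret sharing lower bounds}

Two distributions $\mu_0,\mu_1$ on $\Sigma^n$ are \emph{$(n-1)$-wise indistinguishable} if their marginals on any $n-1$ coordinates agree. Such a pair is a way of sharing a secret bit among $n$ parties with perfect privacy against every proper coalition. Bogdanov, Ishai, Viola, and Williamson~\cite{BIVW16} showed that for lower privacy thresholds the secret can be recovered in $\AC$. We rule this out at the full threshold whenever the shares are short. This is the classical statement behind Theorem~\ref{thm:main}.

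\begin{theorem}\label{thm:shares}
For every $d$ there is a $c_d>0$ such that the following holds. Let $\Sigma=\bits^k$, let $\mu_0,\mu_1$ be $(n-1)$-wise indistinguishable distributions on $\Sigma^n$, and let $f\colon\Sigma^n\to\bits$ have depth $d$ and size $s$. Then
\[
\big|\Exp_{\mu_0}[f]-\Exp_{\mu_1}[f]\big|\le2\cdot2^{-c_dn/(|\Sigma|^{2d+2}\log^{d-1}s)}.
\]
\end{theorem}

In particular, reconstruction in $\AC$ requires shares of $\Omega(\log n)$ bits, however the shares are generated.

\subsection{Structure}

Section~\ref{sec:techniques} states our two tools and explains the ideas behind them. Section~\ref{sec:main} derives all three theorems from the first tool, a \emph{spectral lemma}. Section~\ref{sec:spectral} reduces that lemma to the second tool, a \emph{chain switching lemma}, which is proved in Section~\ref{sec:chain}. Section~\ref{sec:open} lists some open questions.

\section{Techniques}\label{sec:techniques}

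We fix $d$ and $s$ from now on and write
\[
\ell\coloneqq\lceil\log s\rceil,\qquad A\coloneqq2^{2d+8}.
\]
By $\deg$ we mean the degree of a Boolean function as a real multilinear polynomial, with all constant functions having degree $0$.

\subsection{Full pairs}

The main difficulty is that we know almost nothing about the distribution on which $f$ is run. It may be supported on a tiny set of strings that obey many constraints, so there is no reason for a restriction drawn from it to simplify $f$. We therefore look for a property of $\AC$ that holds under \emph{all} distributions at once. A bound on the norm of a matrix is such a property.

Let $\Sigma=\bits^k$ and $f\colon\Sigma^n\to\bits$. Two strings $x,y\in\Sigma^n$ that differ exactly on a set $S$ span a Boolean cube $[x,y]\cong\bits^S$, whose points take each coordinate either from $x$ or from $y$. Call the pair $(x,y)$ \emph{full} if $f$ has degree $|S|$ on this cube. For $r\ge1$, let $B_r(f)$ be the symmetric $0/1$ matrix, indexed by $\Sigma^n$, that marks the full pairs with $|S|=r$.

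\begin{lemma}[Spectral lemma]\label{lem:spectral}
Let $f\colon\Sigma^n\to\bits$ have depth $d$ and size $s$. If $Q,r\ge1$ are integers with $n\ge Q^{d+1}\ell^{d-1}r$, then
\[
\|B_r(f)\|\le\Big(\frac{15A|\Sigma|}{\sqrt Q}\cdot\frac nr\Big)^r.
\]
\end{lemma}

For $r=1$, a pair is full exactly when $f(x)\ne f(y)$. Taking $Q=\lfloor(n/\ell^{d-1})^{1/(d+1)}\rfloor$ gives
\begin{equation}\label{eq:B1}
\|B_1(f)\|\le O_d(|\Sigma|\,n)\cdot(\ell^{d-1}/n)^{1/(2d+2)}.
\end{equation}
(If this $Q$ is zero, use the trivial bound $\|B_1(f)\|\le|\Sigma|n$.) For $\Sigma=\bits$ we have $\|B_1(f)\|=\lambda(f)$, so \eqref{eq:B1} is already Theorem~\ref{thm:lambda} for circuits without preprocessing.

The case $r=1$ would also give a polynomially small correlation in Theorem~\ref{thm:main}. For the optimal bound we instead keep $Q$ constant and take $r=\Theta(n/\ell^{d-1})$.

\subsection{From a large eigenvalue to many chains}

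To see why the spectral lemma should hold, suppose that $\Sigma=\bits$ and $\lambda(f)\ge\varepsilon n$. Then some vertex of the sensitivity graph starts at least $(\varepsilon n)^m$ walks of length $m$. Pretend that no walk flips a coordinate twice. There are at most $n^m/m!$ sets of $m$ coordinates, so one of them is flipped in $\varepsilon^m m!$ different orders. We have found an $m$-dimensional subcube in which $f$ changes its value at every step of an $\varepsilon^m$ fraction of all maximal chains.

The unknown distribution has now disappeared, and we face a question about a uniformly random chain. The price is that we must exclude an event of probability $\varepsilon^m$.

\subsection{Switching along a chain}

We describe a chain by a \emph{labeling} $\tau\in[W]^U$ of a set $U$ of Boolean variables: variable $i$ goes from $0$ to $1$ during \emph{window} $\tau_i$. Window $j$ defines a restriction $\rho_j$, which sets $i$ to $1$ if $\tau_i<j$, sets it to $0$ if $\tau_i>j$, and leaves it free if $\tau_i=j$.

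\begin{lemma}[Chain switching lemma]\label{lem:chain}
Let $Q\ge1$ be an integer, $W=Q^d\ell^{d-1}$, and $m\ge\max(W,|U|)$. Let $f_1,\dots,f_W\colon\bits^U\to\bits$ each have depth $d$ and size $s$. Then for $\bm\tau\sim[W]^U$ and every $K\ge0$,
\[
\Pr\Big[\sum_{j\in[W]}\deg(f_j|_{\bm\rho_j})\ge K\Big]\le A^m\,Q^{-K/2}.
\]
\end{lemma}

The usual switching lemma looks at one restriction and saves a factor for each variable that the restricted circuit must query. One window contains only about $m/W$ variables, which is far too few to beat $\varepsilon^m$. Lemma~\ref{lem:chain} multiplies the savings over all windows, even though the restrictions $\bm\rho_j$ are strongly dependent.

\paragraph{Decoding from both ends.}
Razborov's encoding hides a free variable among the fixed ones by giving it the value that satisfies its term. The decoder finds it again by looking for the first satisfied term. On a chain we cannot simply move a variable, as this changes the restrictions of the other windows.

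Instead, we erase information about its label. To a decoder who reads the chain from left to right, a variable that has not yet been located looks like a $0$. So we can hide, in all windows simultaneously, the variables whose satisfying value is $0$. A decoder who reads from right to left lets us hide those whose satisfying value is $1$. One of the two directions handles at least half of the variables, which accounts for the exponent $K/2$. For depth $d$, we write each label with $d$ digits and use one digit for each layer of gates.

\section{Proof of the Main result}\label{sec:main}

In this section we assume Lemma~\ref{lem:spectral}. We begin with Theorem~\ref{thm:shares}, and then bring in the quantum circuit.

\subsection{Distinguishers have many full pairs}

\begin{lemma}\label{lem:dual}
Let $\mu_0,\mu_1$ be $(n-1)$-wise indistinguishable on $\Sigma^n$. For every $f\colon\Sigma^n\to\bits$ and $1\le r\le n$, the advantage $\alpha\coloneqq|\Exp_{\mu_0}[f]-\Exp_{\mu_1}[f]|$ satisfies
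\[
\tbinom nr\,\alpha\le2^r\,\|B_r(f)\|.
\]
\end{lemma}

\begin{proof}
Put $\nu\coloneqq\mu_0-\mu_1$ and $\mu\coloneqq(\mu_0+\mu_1)/2$, so that $|\nu|\le2\mu$. Indistinguishability says that $\nu$ sums to zero over any one coordinate when all the others are fixed.

Fix $S\subseteq[n]$ of size $r$, and partition $\Sigma^n$ into \emph{fibers} according to the coordinates outside $S$. For $x,y$ in the same fiber define
\[
\partial(x,y)\coloneqq\sum_{T\subseteq S}(-1)^{r-|T|}f(y_T,x_{[n]\setminus T}).
\]
If $x_i=y_i$ for some $i\in S$, the terms cancel in pairs. Otherwise $\partial(x,y)$ is the top coefficient of $f$ on $[x,y]$. Thus $\partial(x,y)\neq0$ only if $(x,y)$ is a full pair differing exactly on $S$. Also, $|\partial(x,y)|\le2^{r-1}$.

Consider a fiber $\Phi$ and let $x$ be its heaviest point under $\mu$. Each term of $\partial(x,y)$ with $T\ne S$ is independent of some $y_i$ with $i\in S$, so it vanishes when summed against $\nu(y)$ over $y\in\Phi$. Hence
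\[
\sum_{y\in\Phi}\nu(y)f(y)=\sum_{y\in\Phi}\nu(y)\,\partial(x,y).
\]
By the choice of $x$ we have $|\nu(y)|\le2\sqrt{\mu(x)\mu(y)}$. Summing over the fibers gives
\[
\alpha\le2^r\sum_{\substack{(x,y)\text{ full,}\\\text{differing exactly on }S}}\sqrt{\mu(x)\mu(y)}.
\]
Now sum over all $S$. The right-hand side becomes $2^r\sqrt\mu^{\,\top}B_r(f)\sqrt\mu$, and $\sqrt\mu$ is a unit vector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shares}]
Let $Q\coloneqq(60A|\Sigma|)^2$ and $r\coloneqq\lfloor n/(Q^{d+1}\ell^{d-1})\rfloor$. If $r\ge1$, Lemma~\ref{lem:spectral} gives $\|B_r(f)\|\le(n/4r)^r\le4^{-r}\binom nr$, and so $\alpha\le2^{-r}$ by Lemma~\ref{lem:dual}. For $r=0$ this bound is trivial. Since $\ell\le2\log s$, the theorem holds with $c_d=2^{1-d}(60A)^{-2d-2}$.
\end{proof}

\subsection{From quantum circuits to shares}

The only quantum ingredient is the following light cone argument, which appears in a similar form in~\cite{Slo24}.

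\begin{lemma}\label{lem:cones}
Let $\bm C$ be a depth-$D$ preprocessor and let $\Sigma=\bits^k$ with $k=2^D+1$. Then $[n]$ can be partitioned into at most $4^D$ classes, each class $I$ having the following property. For every fixing of the inputs outside $I$, the bits of $(x_I,\bm C(x))$ can be regrouped and padded with zeros into a string $\bm o$ and blocks $\bm y\in\Sigma^I$, so that for each $i\in I$:
\begin{enumerate}[label=(\roman*),noitemsep,topsep=2pt]
\item the first bit of $\bm y_i$ is $x_i$;
\item flipping $x_i$ does not change the joint distribution of $\bm o$ and $\bm y_{I\setminus\{i\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be the unitary applied by $\bm C$, and let $L_i$ be the forward light cone of input qubit $i$. Each cone has at most $2^D$ qubits and each qubit lies in at most $2^D$ cones. So each cone meets fewer than $4^D$ others, and greedy coloring gives at most $4^D$ classes with pairwise disjoint cones.

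For a class $I$, let $\bm y_i$ consist of $x_i$ and the outcomes on $L_i$, and let $\bm o$ consist of the remaining outcomes. Flipping $x_i$ conjugates the final state by $VX_iV^\dagger$. This unitary acts only on $L_i$, so the reduced state outside $L_i$ is unchanged.
\end{proof}

Once the inputs outside $I$ and a value $o$ are fixed, $f$ becomes a circuit $f_o\colon\Sigma^I\to\bits$ of depth $d$ and size $s$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a class with $|I|\ge n/4^D$ and fix the inputs outside $I$ arbitrarily. By~(ii), $\bm o$ is independent of $\bm x_I$. Condition on $\bm o=o$, and let $\mu_b$ be the distribution of $\bm y$ given that $\bm x$ has parity $b$.

Fix $i\in I$. For either value of $b$ the string $\bm x_{I\setminus\{i\}}$ is uniform, and by (ii) it alone determines the conditional distribution of $\bm y_{I\setminus\{i\}}$. So $\mu_0$ and $\mu_1$ are $(|I|-1)$-wise indistinguishable. The conditional success probability equals $\frac12+\frac12(\Exp_{\mu_1}[f_o]-\Exp_{\mu_0}[f_o])$. Bound it by Theorem~\ref{thm:shares} and average over $o$ and the fixed inputs. We obtain the theorem with $c=c_d\,4^{-D}|\Sigma|^{-2d-2}$.
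\end{proof}

\subsection{Other functions}

\begin{proof}[Proof of Theorem~\ref{thm:lambda}]
Split the edges of the sensitivity graph of $g$ according to the class of the flipped coordinate. The adjacency matrix of class $I$ is block diagonal, with one block for each fixing of the inputs outside $I$. By the triangle inequality, some class and some fixing give a function $g'\colon\bits^I\to\bits$ with $\lambda(g')\ge\lambda(g)/4^D$. Let $v$ be a nonnegative unit eigenvector for $\lambda(g')$.

For $x\in\bits^I$ let $P_x$ be the distribution of $(\bm o,\bm y)$. Consider an edge $(x,x')$ of the sensitivity graph of $g'$ in direction $i$. By (ii), we can couple $P_x$ and $P_{x'}$ so that the two samples agree outside block $i$. The values of $f$ on them differ with probability at least $1/3$. A coupling gives each pair a mass of at most the geometric mean of its two marginal masses, so
\[
\sum_{o,y,y'}\sqrt{P_x(o,y)P_{x'}(o,y')}\;B_1(f_o)(y,y')\ge1/3.
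\]
By (i) the distributions $P_x$ have disjoint supports, and thus $u\coloneqq\sum_xv(x)\sqrt{P_x}$ is a unit vector. Summing over the edges with weights $v(x)v(x')$ gives
\[
\lambda(g')/3\le u^\top\Big(\bigoplus_oB_1(f_o)\Big)u\le\max_o\|B_1(f_o)\|.
\]
We finish by~\eqref{eq:B1}, whose right-hand side increases with the number of blocks.
\end{proof}

\section{Spectral Lemma}\label{sec:spectral}

Here we derive Lemma~\ref{lem:spectral} from Lemma~\ref{lem:chain}. Let $B\coloneqq B_r(f)$, $W\coloneqq Q^d\ell^{d-1}$, and $m\coloneqq Wr$. By assumption $m\le n/Q$. Since $B$ is symmetric and nonnegative, $\|B\|^W=\|B^W\|$ is at most the largest row sum of $B^W$. It therefore suffices to fix $x^0\in\Sigma^n$ and show that the number $N$ of walks $x^0,x^1,\dots,x^W$ in the graph of $B$ satisfies
\begin{equation}\label{eq:walks}
N\le\Big(\frac{15A|\Sigma|}{\sqrt Q}\cdot\frac nr\Big)^m.
\end{equation}

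\paragraph{Describing a walk.}
Let $S_j$ be the set of $r$ coordinates changed in step $j$. Let $U$ be the set of coordinates changed exactly once during the walk. Let $R$ be the set of pairs $(i,j)$ such that $i\in S_j$ and $i$ is changed more than once. Then $|U|+|R|=m$. A walk is determined by:
\begin{itemize}[noitemsep,topsep=2pt]
\item its \emph{shape} $(U,R)$;
\item the new symbol written for each $i\in U$ and for each $(i,j)\in R$, giving at most $|\Sigma|^m$ choices;
\item the labeling $\tau\in[W]^U$ that says when each $i\in U$ is changed.
\end{itemize}

We record one more piece of data. The function $f$ has full degree on $[x^{j-1},x^j]$. The top coefficient of a multilinear polynomial is the difference of the top coefficients of its two restrictions in any one variable. So we can \emph{freeze} each coordinate of $S_j\setminus U$ at its old or its new symbol in such a way that the remaining function has degree $|S_j\cap U|$. Over all $j$, this is one of $2^{|R|}\le2^m$ choices.

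\paragraph{Counting the labelings.}
Fix the shape, the symbols, and the frozen values. Define $f_j\colon\bits^U\to\bits$ by letting $f_j(z)$ be the value of $f$ on the following string:
\begin{itemize}[noitemsep,topsep=2pt]
\item a coordinate $i\in U$ holds $x^0_i$ if $z_i=0$, and its new symbol if $z_i=1$;
\item a coordinate with $(i,j)\in R$ holds its frozen value for step $j$;
\item any other coordinate holds $x^j_i$, which is determined by $x^0$, $R$, and the symbols.
\end{itemize}
The functions $f_j$ do not depend on $\tau$. Each has depth $d$ and size $s$, because every input bit of $f$ has been replaced by a constant or a literal. If $\tau$ completes our data to a walk, then $\deg(f_j|_{\rho_j})=|S_j\cap U|$ for each $j$, and these degrees add up to $|U|$. By Lemma~\ref{lem:chain} there are at most $W^{|U|}A^mQ^{-|U|/2}$ such labelings. Using $|U|=m-|R|$, we get
\begin{equation}\label{eq:shapes}
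N\le\Big(\frac{2A|\Sigma|}{\sqrt Q}\Big)^m\sum_{(U,R)}W^{|U|}Q^{|R|/2}.
\end{equation}

\paragraph{Counting the shapes.}
Let $p\coloneqq r/n$ and $\beta\coloneqq Wp=m/n\le1/Q$. Multiply the sum in~\eqref{eq:shapes} by $p^m=p^{|U|+|R|}$ and then drop the constraint $|U|+|R|=m$. The result factors over the coordinates, each of which is unused, lies in $U$, or occurs in $R$ with a set of $a\ge2$ steps:
\[
p^m\sum_{(U,R)}W^{|U|}Q^{|R|/2}\le\Big(1+\beta+\sum_{a\ge2}\tbinom Wa(p\sqrt Q)^a\Big)^n.
\]
As $\beta\sqrt Q\le1$, the inner sum is at most $\sum_{a\ge2}(\beta\sqrt Q)^a/a!\le\beta^2Q\le\beta$. So the right-hand side is at most $(1+2\beta)^n\le e^{2m}$. Since $2e^2<15$, substituting into~\eqref{eq:shapes} proves~\eqref{eq:walks}. \qed

\section{Chain Switching Lemma}\label{sec:chain}

We prove Lemma~\ref{lem:chain} in three steps. First, we define a process that evaluates all the functions $f_j|_{\rho_j}$ by exposing variables. Second, we give a short code for each labeling on which the process can expose many variables. Third, we show how to decode it.

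\subsection{Exposing variables}

We may assume that every gate of $f_j$ has a path to the output gate. Give the output gate \emph{level} $d$, and give every other gate a level equal to its height. A gate of level $h$ then reads only literals, constants, and gates of lower level. Set
\[
w_1\coloneqq1,\qquad w_2=\dots=w_d\coloneqq\ell,\qquad q_h\coloneqq Qw_h.
\]
Since $W=q_1\cdots q_d$, we can identify $[W]$ with $[q_1]\times\dots\times[q_d]$ in lexicographic order. We write $j^h$ for the $h$th \emph{digit} of $j\in[W]$, and $j^{\le h}$ for its first $h$ digits.

Fix a labeling $\tau$ and a string $z\in\bits^U$. Let $y^j\in\bits^U$ be the completion of $\rho_j$ that gives each free variable $i$ the value $z_i$. For $E\subseteq U$ and $0\le h\le d$, define the restriction $\rho_{j,h}(E)$ as follows:
\[
\text{$i$ is free if $i\notin E$ and $\tau_i^{\le h}=j^{\le h}$; every other $i$ is set to $y^j_i$.}
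\]
Increasing $h$ or enlarging $E$ extends this restriction, and $y^j$ extends all of them. Note also:
\begin{equation}\label{eq:view}
\text{$\rho_{j,h}(E)$ is determined by $E$, $\tau_E$, $z_E$, and the first $h$ digits of all labels.}
\end{equation}

Recall the \emph{canonical decision tree} of a DNF under a restriction. It selects the first term not falsified so far. If there is none, it outputs $0$, and if that term has no free variables, it outputs $1$. Otherwise it queries all free variables of the term and repeats.

\paragraph{The process.}
We maintain a set $E$ of \emph{exposed} variables, and write $E_h$ for its value after phase $h$, with $E_0=\emptyset$. Let $u_h\coloneqq\ell$ for $h<d$, and $u_d\coloneqq1$. Phase $h=1,\dots,d$ has two steps.
\begin{enumerate}[label=(P\arabic*)]
\item For each $j$ and each level-$h$ gate $g$ of $f_j$, let $F_{j,g}$ be the first DNF of width at most $w_h$, in some fixed enumeration, that computes $g$ or $\neg g$ under $\rho_{j,h-1}(E_{h-1})$.
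\item For $j=1,\dots,W$, repeat the following as long as possible. Find the first level-$h$ gate $g$ of $f_j$ such that the canonical tree of $F_{j,g}$ under $\rho_{j,h}(E)$ has a root-to-leaf path with at least $u_h$ queries. Take the first such path and add its variables to $E$.
\end{enumerate}
We call one iteration in (P2) a \emph{round}. The answers along its path need not agree with $z$, as the path serves only to select variables.

\begin{claim}\label{cl:process}
The process is well defined, and $\sum_j\deg(f_j|_{\rho_j})\le\max_z|E_d|$ for every $\tau$.
\end{claim}

\begin{proof}
Each round exposes new variables, so (P2) terminates. After phase $h$, each level-$h$ gate of $f_j$ has a decision tree of depth less than $u_h$ under $\rho_{j,h}(E_h)$, and hence under every extension of it. So at the start of phase $h$, all inputs of a level-$h$ gate have decision trees of depth at most $w_h$. An OR of such trees, or the negation of an AND of them, is a DNF of width at most $w_h$. This justifies (P1).

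After phase $d$, the circuit $f_j$ is constant under $\rho_{j,d}(E_d)$, and this constant is $f_j(y^j)$. By~\eqref{eq:view}, the process looks at $z_i$ only after exposing $i$. For fixed $\tau$, it is therefore a decision tree in $z$ of depth $\max_z|E_d|$ that computes $\prod_j(1-2f_j(y^j))$. The $j$th factor is nonzero and has degree $\deg(f_j|_{\rho_j})$, and different factors involve disjoint sets of variables. Hence the degrees add. Decision tree depth is at least degree, and the claim follows.
\end{proof}

\subsection{Encoding}

Call $\tau$ \emph{bad} if $\sum_j\deg(f_j|_{\rho_j})\ge K$. For each bad $\tau$, use Claim~\ref{cl:process} to fix a $z$ with $|E_d|\ge K$.

Each exposed variable $i$ is queried in exactly one round, on behalf of exactly one term. Let $\phi_i\in[d]$ be the phase of that round. Let $\sigma_i$ be the value of $i$ that satisfies its literal in that term, and let $\pi_i$ be its value on the path. For unexposed variables set $\phi_i=\sigma_i=\pi_i=0$.

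Let $b_h$ be the more common value of $\sigma_i$ among the variables of phase $h$, with ties going to $0$. Call an exposed variable $i$ \emph{hidden} if $\sigma_i=b_{\phi_i}$. The set $H$ of hidden variables has size at least $K/2$.

The code of $\tau$ has five parts. For each we bound the number of possibilities, given the earlier parts.
\begin{enumerate}[label=(E\arabic*)]
\item The strings $z,\sigma,\pi,\phi$. They determine all $b_h$, all $E_h$, and $H$. There are at most $(8(d+1))^m$ possibilities.
\item The labeling $\tau$, with digit number $\phi_i$ erased from $\tau_i$ for each $i\in H$. There are at most $W^{|U|}/\prod_{i\in H}q_{\phi_i}$ possibilities.
\item A list with one entry for each exposed variable, in the order of exposure. An entry does not name its variable. It says only whether the variable is hidden, and whether it starts a new round, starts a new term within a round, or neither. There are at most $6^m$ possibilities.
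\item For each hidden entry, the position of its variable within its term. There are at most $\prod_{i\in H}w_{\phi_i}$ possibilities.
\item For each round, its window $j$ and its gate $g$. Phases before $d$ have at most $m/\ell$ rounds in total, and phase $d$ uses only output gates, so the gates contribute at most $s^{m/\ell}\le2^m$. The windows of a phase with $t$ rounds form a nondecreasing sequence, for which there are at most $2^{W+t}$ options. In all there are at most $2^m\cdot2^{dW+m}\le2^{(d+2)m}$ possibilities.
\end{enumerate}
Since $q_h=Qw_h$, parts (E2) and (E4) together contribute at most $W^{|U|}Q^{-|H|}$. The number of codes is thus at most
\[
\big(192(d+1)2^d\big)^m\cdot W^{|U|}Q^{-K/2}\le W^{|U|}\cdot A^mQ^{-K/2}.
\]
Lemma~\ref{lem:chain} follows once we show that the code determines $\tau$.

\subsection{Decoding}

We recover the digits in the order $h=1,\dots,d$. Suppose that the decoder knows the first $h-1$ digits of all labels. It then knows the whole label of every variable in $E_{h-1}$. By~\eqref{eq:view}, it can compute all the DNFs $F_{j,g}$ of phase $h$. It also knows digit $h$ of every label, except for the hidden variables of phase $h$. Call such a variable \emph{pending} until its digit has been recovered.

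\paragraph{The order of replay.}
Divide the rounds of phase $h$ into \emph{groups} according to the prefix $j^{\le h}$ of their window. A variable exposed in a group has the same prefix as that group. Consequently, $\rho_{j,h}(E)$ does not depend on which variables have been exposed in the \emph{other} groups of this phase: they are set according to $y^j$ whether or not they lie in $E$. The groups can therefore be replayed in any order.

The decoder replays them in increasing order if $b_h=0$, and in decreasing order if $b_h=1$. Inside a group it follows the original order, one term at a time, as listed in (E3) and (E5). For each term it will identify the variables queried on behalf of that term, and so learn that their $h$th digit is $j^h$.

\paragraph{Finding the next term.}
Suppose this has been done for all earlier terms in the order of replay, and let $T$ be the next term, in a round with window $j$ and gate $g$. Let $\rho$ be the restriction under which the canonical tree selected $T$. That is, $\rho$ is $\rho_{j,h}(E)$ at the start of the round, extended by $\pi$ on the variables queried for earlier terms of the round. Let $v\in\bits^U$ be the completion of $\rho$ that gives each free variable $i$ the value $\sigma_i$.

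\begin{claim}\label{cl:decode}
The decoder can compute $v$. For each variable that is not pending, it can also tell whether that variable is free in $\rho$.
\end{claim}

\begin{proof}
First let $i$ be a variable that is not pending, so $\tau_i^{\le h}$ is known. If $\tau_i^{\le h}\ne j^{\le h}$, then $i$ is not free, and comparing the two prefixes gives $v_i=y^j_i$. If the prefixes agree, the decoder knows which of three cases holds.
\begin{itemize}[noitemsep,topsep=2pt]
\item It was exposed in an earlier phase, or in an earlier round of this group. Then its whole label is known, and so is $v_i=y^j_i$.
\item It was queried for an earlier term of this round. Then $v_i=\pi_i$.
\item Neither of these holds. Then $i$ is free and $v_i=\sigma_i$.
\end{itemize}

Now let $i$ be pending. If $\tau_i^{\le h-1}\ne j^{\le h-1}$, comparing prefixes again gives $v_i$. Otherwise we claim that $v_i=b_h$, whatever the missing digit is. As $i$ has not been identified yet, it is exposed either in the current group or in a group that is replayed later. In the first case $i$ is still free in $\rho$, so $v_i=\sigma_i=b_h$ because $i$ is hidden. In the second case our order of replay ensures that $\tau_i>j$ if $b_h=0$, and that $\tau_i<j$ if $b_h=1$. Either way $v_i=y^j_i=b_h$.
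\end{proof}

All terms of $F_{j,g}$ before $T$ are falsified by $\rho$, and hence by $v$. The term $T$ is not falsified by $\rho$, and $\sigma$ satisfies its free literals. So $T$ is the first term of $F_{j,g}$ that $v$ satisfies, and the decoder can find it. The variables queried for $T$ are its free variables under $\rho$. Those that are not pending are recognized by Claim~\ref{cl:decode}, and the pending ones are pointed out by (E4).

When the phase has been replayed, no variable is pending, so digit $h$ of every label is known. After phase $d$ the decoder has recovered $\tau$. This proves Lemma~\ref{lem:chain}. \qed

\section{Open questions}\label{sec:open}

\paragraph{Sharper bounds.}
Theorem~\ref{thm:main} is tight for constant $D$, but several other parameters are not settled.
\begin{itemize}[noitemsep]
\item Is the spectral sensitivity of $\AC$ at most $\sqrt n\cdot\log^{O(1)}n$? The OR function attains $\sqrt n$. Our encoding saves at most one of the $d$ digits of each label.
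\item How long must the shares be in Theorem~\ref{thm:shares} before reconstruction in $\AC$ becomes possible? The answer lies between $\Omega(\log n)$ bits and the $n^4$ bits of Section~\ref{sec:long}.
\item For polynomial $s$, our proof gives correlation $2^{-n^{\Omega(1)}}$ up to quantum depth $D=\log\log n-O_d(1)$. Does this extend to depth $\varepsilon\log n$?
\end{itemize}

\paragraph{Decision problems.}
Is there any total Boolean function that $\AC\circ\QNC$ computes with bounded error but $\AC$ does not? By Theorem~\ref{thm:lambda}, it would have to have spectral sensitivity $n^{1-\Omega(1)}$.

\end{document}
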